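\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[T1]{fontenc}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem*{cor1}{Corollary 1}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\Acal}{\mathcal A}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Qcal}{\mathcal Q}
\newcommand{\Scal}{\mathcal S}
\newcommand{\Tcal}{\mathcal T}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\PP}{\mathbf P}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Grif}{\mathrm{Grif}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
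\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{Chern numbers of Hodge bundles in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all the universal linear inequalities between the Chern numbers of the Hodge bundle of a complete family of abelian varieties in characteristic $p$, with or without a principal polarization. They are given by Schur polynomials, or Schur $Q$-polynomials, in which the $j$-th Chern character is divided by $p^j-1$. This follows from a result for any split reductive group $G$: the Chern numbers of $F$-crystals with $G$-structure over perfections of projective varieties span the same cone as those of the Schubert varieties of the affine Grassmannian.
\end{abstract}
\maketitle

\section*{Introduction}

Let $A$ be an abelian scheme over a projective variety $Z$ of dimension $d$, and let $\Omega$ be its Hodge bundle. Over the complex numbers, $\Omega$ is nef by a theorem of Griffiths \cite{Gri}. Hence the Schur polynomial $\Delta_\lambda:=\det(c_{\lambda_i+j-i})$ satisfies $\int_Z\Delta_\lambda(\Omega)\geq 0$ for each partition $\lambda$ of $d$. Indeed, Fulton and Lazarsfeld \cite{FL} showed that the $\Delta_\lambda$ generate the cone of polynomials which are nonnegative on all nef bundles. Over an algebraically closed field $k$ of characteristic $p$, the determinant of $\Omega$ is still nef. However, Moret-Bailly \cite{MB} found a family over $\PP^1$ with $\Omega=\Ocal(p)\oplus\Ocal(-1)$, and $c_2(\Omega)$ can be negative on a surface. The problem is to find the inequalities which take the place of Schur positivity. Dually, one wants to know which Chern numbers occur for complete subvarieties of the moduli space $\Acal_g$.

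Positivity on Shimura varieties modulo $p$ is usually studied through the stack of $G$-zips and the Ekedahl-Oort stratification. The closed strata carry Hasse invariants \cite{GK2}, their classes are tautological \cite{EG,WZ}, and Koskivirta \cite{Kos1} described their normalizations by means of canonical flags. For divisors, this approach led to the cone conjecture \cite{GK1,Kos2}. In higher codimension, Cooper and Goldring \cite{CG} compare effective tautological classes with the classes of strata. The canonical flag is obtained by iterating Frobenius and Verschiebung on a Dieudonn\'e module modulo $p$. Here we iterate Frobenius on the Dieudonn\'e module itself.

Write $\QQ[c_1,c_2,\dots]=\QQ[\ch_1,\ch_2,\dots]$, where $\ch_j$ is the $j$-th Chern character. Let $P\mapsto P^{[p]}$ be the ring automorphism given by
\[
\ch_j\longmapsto \frac{\ch_j}{p^j-1}.
\]
For a strict partition $\lambda$, let $Q_\lambda$ be the Schur $Q$-polynomial (see section \ref{subsec Schur}).

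\begin{thm1}[Th.~\ref{thm ab}]
Let $P\in\QQ[c_1,c_2,\dots]$ be homogeneous of degree $d\geq1$, and let $Z$ range over projective $k$-varieties of dimension $d$.
\begin{enumerate}[(i)]
\item One has $\int_ZP(\Omega)\geq0$ for all abelian schemes over all $Z$ if and only if $P$ is a nonnegative combination of the $\Delta_\lambda^{[p]}$. The same holds for $p$-divisible groups.
\item One has $\int_ZP(\Omega)\geq0$ for all principally polarized abelian schemes over all $Z$ if and only if $P$ is a nonnegative combination of the $Q_\lambda^{[p]}$ modulo $(\ch_2,\ch_4,\dots)$.
\end{enumerate}
\end{thm1}

For example, the optimal inequalities for abelian schemes over a surface, and for principally polarized ones over a threefold, are respectively
\[
-\frac{1}{p-1}\,c_1^2\leq c_2\leq\frac{p}{p-1}\,c_1^2,
\qquad
-\frac{p}{2(p-1)^2}\,c_1^3\leq c_3\leq\frac{p^2-p+1}{4(p-1)^2}\,c_1^3 .
\]
Since $p^dP^{[p]}$ tends to $P$ as $p\to\infty$, Schur positivity reappears in the limit.

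\begin{cor1}[Cor.~\ref{cor cone}]
Let $g\geq2d$. The Chern numbers of $\Omega$ on the complete $d$-dimensional subvarieties of $\Acal_g\otimes k$ span a closed simplicial cone. Its extremal rays are given by supersingular families over the Schubert varieties of a Lagrangian Grassmannian.
\end{cor1}

For a fixed $g<2d$ the inequalities remain valid, but we do not claim that they are optimal.

Theorem 1 is a consequence of a group-theoretical statement. Let $G$ be a split reductive group over $\ZZ_p$ and $q$ a power of $p$. A $G$-shtuka on $Z$ is an $F$-crystal with $G$-structure on the perfection of $Z$, relative to the $q$-Frobenius. No condition is imposed on its Hodge or Newton polygons. For each representation $V$, the relative position of the crystal and its image under Frobenius defines a virtual bundle $h_V$, and we put $\ch_j(\kappa_V):=\ch_j(h_V)/(q^j-1)$. Similarly, the universal lattice defines a virtual bundle $\tau_V$ on the affine Grassmannian $\Gr$ of $G$. Let $\Scal_d$ be the finite set of $d$-dimensional Iwahori orbit closures in the neutral component of $\Gr$.

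\begin{thm2}[Th.~\ref{mainthm}]
For any $G$-shtuka on a projective variety $Z$ of dimension $d$, there are rational numbers $a_S\geq0$ such that
\[
\int_ZP(\kappa)=\sum_{S\in\Scal_d}a_S\int_SP(\tau)
\]
for every polynomial $P$ of degree $d$ in the Chern characters. Conversely, each $S\in\Scal_d$ arises in this way, up to a positive multiple.
\end{thm2}

Thus $Z$ behaves numerically as if it had a period map to $\Gr$, although its isocrystal need not be constant. The theorem gives nef tautological classes in every codimension on Shimura varieties of Hodge type (Corollary \ref{cor Shimura}). It also applies to the cohomology of smooth proper families, in any degree and for any $p$ (Corollary \ref{cor families}).

The earlier positivity results closest to ours concern nefness or ampleness of bundles. See \cite{Ale,Yang} for automorphic bundles, \cite{Yuan} for Hodge bundles up to isogeny, and \cite{Sun} for positivity of Frobenius type. For a constant isocrystal and $d=1$, Theorem 2 amounts to the nefness of the determinant bundle of Bhatt and Scholze \cite{BS}, and our definition of $h_V$ follows their construction. Inverting ``Frobenius minus one'' is familiar from Hasse invariants \cite{GK2} and from tautological classes of global shtukas \cite{FYZ}. The rings which connect mixed and equal characteristic were used by Bando \cite{Ban}. The extremal families generalize Moret-Bailly's, and the polarized ones appear in work of Harashita \cite{Har}.

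The paper is organized as follows. Section 1 attaches a virtual bundle to a pair of lattices. In section 2, we deform such a pair to equal characteristic without changing its Chern numbers. In section 3, we apply this to the $n$-th iterate of Frobenius. The result is an effective cycle in a twisted affine Grassmannian, with Chern numbers of size $q^{nd}$. Removing the twist changes them by $O(nq^{n(d-1)})$, and Theorem 2 follows. Section 4 treats Hodge bundles and proves Theorem 1.

\section{Review of lattices over perfect schemes}

\subsection{Conventions}
We fix an algebraically closed field $k$ of characteristic $p$ and a power $q$ of $p$. A variety is an integral quasi-projective $k$-scheme. An alteration is a projective, surjective, generically finite morphism of varieties. The perfection $Y^\pf$ of a variety $Y$ is the limit of a tower of finite radicial alterations. Hence finitely many vector bundles on $Y^\pf$, and maps between them, are defined on an alteration of $Y$. The same holds for torsors under linear algebraic groups.

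Suppose that $Y$ is projective and that some Chern classes are defined on an alteration $Y'\to Y$. We then write $\int_Y$ for $\deg(Y'/Y)^{-1}\int_{Y'}$. By the projection formula, this number is unchanged if $Y'$ is altered further. Pullbacks are often omitted from the notation.

Let $F$ be the absolute $q$-Frobenius. By the splitting principle, one has $\ch_j(F^*E)=q^j\ch_j(E)$ for any vector bundle $E$.

\subsection{The rings $D_t$}
Let $R$ be a perfect $k$-algebra and $t\in R$, with Teichm\"uller lift $[t]\in W(R)$. Define $D_t(R)$ as the $u$-adic completion of
\[
W(R)[u]/(p-[t]u).
\]
Since $W(R)$ has no $p$-torsion, this ring has no $u$-torsion, and neither does its completion. Moreover $D_t(R)/u=R$. Each element of $D_t(R)[1/u]$ therefore has a unique expansion $\sum_{i\gg-\infty}[x_i]u^i$ with $x_i\in R$. For an inclusion $R\subset K$ of perfect rings, we deduce
\begin{equation}\label{intersection}
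D_t(R)[1/u]\cap D_t(K)=D_t(R).
\end{equation}
If $t$ is a unit, then $D_t(R)=W(R)$ and $u=[t]^{-1}p$. If $t=0$, then $D_t(R)=R[[u]]$, and the map $W(R)\to D_0(R)$ factors through $R$. If $K$ is a perfect field, then $D_t(K)$ is a complete discrete valuation ring with uniformizer $u$.

\subsection{Lattices}
Let $Y$ be a variety with a regular function $t$. The rings $D_t(R)$ form a Zariski sheaf on $Y^\pf$. A \emph{lattice} on $Y$ is a locally free module of finite rank over this sheaf. We fix a lattice $M$, and consider lattices $N$ with an identification $N[1/u]=M[1/u]$. By quasi-compactness, $u^mM\subset N\subset u^{-m}M$ for some $m$. Let $K$ be the perfection of $k(Y)$.

\begin{lemma}\label{lem lattices}\
\begin{enumerate}[(1)]
\item An inclusion of lattices which holds over $K$ holds on $Y$.
\item The map $N\mapsto M/N$ is a bijection from lattices with $uM\subset N\subset M$ to quotient bundles of $M/uM$. It commutes with pullback.
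\item Any $D_t(K)$-lattice $N_K\subset M_K[1/u]$ extends to a lattice after an alteration of $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply \eqref{intersection} to the matrix comparing two local bases.

For (2), let $uM\subset N\subset M$. Consider the cokernels of $N/uN\to M/uM$ and of $u:M/uM\to N/uN$. Their fiber dimensions are upper semicontinuous and add up to the rank of $M$, so they are constant. Since $Y^\pf$ is reduced, $M/N$ is a vector bundle. Conversely, given a quotient bundle, choose a local basis $e_1,\dots,e_r$ of $M$ such that $e_1,\dots,e_a$ map to zero and the others map to a basis. The kernel is then free on $e_1,\dots,e_a,ue_{a+1},\dots,ue_r$. This description is stable under pullback.

For (3), we may assume $N_K\subset M_K$. Put $N_{i,K}:=N_K+u^iM_K$, and suppose that $N_{i,K}$ extends to a lattice $N_i$. The quotient $N_{i,K}/N_{i+1,K}$ gives a $K$-point of a Grassmann bundle of $N_i/uN_i$. After a radicial alteration, this is a rational section of a Grassmann bundle over $Y$. It becomes regular on the closure of its graph. By (2), we obtain an extension of $N_{i+1,K}$. Finally, $N_{i,K}=N_K$ for large $i$.
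\end{proof}

\subsection{The index of two lattices}
Let $N\subset M$ be lattices. By Lemma \ref{lem lattices}, after an alteration there is a chain of lattices $M=N_0\supset\dots\supset N_r=N$ with $uN_i\subset N_{i+1}$. In the Grothendieck group of vector bundles, define
\[
[M:N]:=\sum_i\,[N_i/N_{i+1}].
\]

\begin{lemma}
Two chains give the same class after a further alteration.
\end{lemma}

\begin{proof}
Let $(N_i)_{i\leq r}$ and $(N'_j)_{j\leq r'}$ be two chains. After an alteration, the generic intersections $N_{i,K}\cap N'_{j,K}$ extend to lattices $N_{ij}$. By Lemma \ref{lem lattices}(1), these decrease in $i$ and $j$ and satisfy $uN_{ij}\subset N_{i+1,j+1}$. Each monotone path from $(0,0)$ to $(r,r')$ thus gives a chain. The two extreme paths give the original chains, followed by repetitions of $N$. Moving a path across a square does not change the sum, because both routes contribute the class of the vector bundle $N_{ij}/N_{i+1,j+1}$.
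\end{proof}

For arbitrary $M,N$, put $[M:N]:=[M':N]-[M':M]$, where $M'$ is any lattice containing both. The following properties are immediate, all equalities being understood after an alteration.
\begin{enumerate}[(a)]
\item One has $[M:N]+[N:N']=[M:N']$.
\item The index commutes with pullback along any morphism of varieties. When $t=1$, it also commutes with $F^*$.
\item When $t=0$ and $N\subset M$, the $\Ocal$-module $M/N$ is a vector bundle of class $[M:N]$.
\end{enumerate}

\begin{lemma}\label{lem constant}
Let $N\subset M$, and assume that the elementary divisors of $N_y\subset M_y$ are the same at all closed points $y$. Put $H:=M/uM$. The images of $M_y\cap u^{-i}N_y$ in $H_y$ are the fibers of a subbundle $C_i\subset H$, and $[M:N]=\sum_{i\geq0}[H/C_i]$.
\end{lemma}

\begin{proof}
We show by induction that $N_i:=N+u^iM$ is a lattice with fibers $N_y+u^iM_y$. The quotient $N_i/N_{i+1}$ is the cokernel of $N/uN\to N_i/uN_i$. This map has constant rank by assumption, so Lemma \ref{lem lattices}(2) gives the claim for $i+1$. Multiplication by $u^i$ is a surjection $H\to N_i/N_{i+1}$, and its kernel has the stated fibers.
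\end{proof}

\section{Degeneration to equal characteristic}

\subsection{The affine Grassmannian}
Let $G$ be a split connected reductive group over $\ZZ_p$, with a Borel pair $(B,T)$. Representations of $G$ are taken on nonzero finite free $\ZZ_p$-modules. A \emph{Chern polynomial} of degree $d$ is a rational polynomial $P$ in symbols $\ch_j(V)$, for $j\geq1$ and $V$ a representation, which is homogeneous of degree $d$ when $\ch_j(V)$ has degree $j$. Given classes $x=(x_V)_V$, we write $P(x)$ for the result of substituting $\ch_j(x_V)$ for $\ch_j(V)$. We always assume $d\geq1$.

Let $\Gr$ be the usual affine Grassmannian over $k$, with $k$-points $G(k((u)))/G(k[[u]])$. It is ind-projective. A point $g$ gives the lattice $gV[[u]]$, where $V[[u]]$ stands for $V\otimes k[[u]]$ or its base change. On each subvariety of $\Gr$ we obtain a class
\[
\tau_V:=[V[[u]]:gV[[u]]].
\]
For large $m$, it differs from the vector bundle $u^{-m}V[[u]]/gV[[u]]$ by a trivial bundle. By a Schubert variety we mean the closure of an Iwahori orbit in the neutral component. Those of dimension $d$ form a finite set $\Scal_d$.

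\begin{lemma}\label{lem Schubert}
Let $z$ be an effective $d$-cycle on $\Gr$ with rational coefficients. There are $a_S\geq0$ such that $\int_zP(\tau)=\sum_{S\in\Scal_d}a_S\int_SP(\tau)$ for all Chern polynomials $P$ of degree $d$.
\end{lemma}

\begin{proof}
Translation by an element of $G(k((u)))$ changes $\tau_V$ by a trivial class. We may therefore move each component of $z$ to the neutral component. Then $z$ lies in a projective variety on which the Iwahori group acts through a connected solvable algebraic group, with finitely many orbits. For such an action, every effective cycle is rationally equivalent to an effective invariant cycle (\cite{Hir}).
\end{proof}

\subsection{The degeneration}
A \emph{Witt torsor} on a variety $Z$ is a compatible system $\Tcal$ of $G$-torsors over the rings $W(R)$, for $\Spec(R)\subset Z^\pf$ open. It attaches to each representation a lattice for $t=1$. We denote by $\overline\Tcal$ its reduction modulo $p$.

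Let $Z$ be projective of dimension $d$, and let $\Tcal,\Tcal'$ be Witt torsors with an isomorphism $\Tcal'[1/p]\simeq\Tcal[1/p]$. Write $M_V$ and $N_V$ for the lattices attached to $\Tcal$ and $\Tcal'$, and put $\Vcal:=M_V/pM_V$. Fix a finite set $\Sigma$ of representations, containing some $V_0$ for which $G\to GL(V_0)$ is a closed immersion.

\begin{proposition}\label{prop degeneration}
There exist finitely many projective varieties $C$ of dimension $d$, with morphisms $C\to Z$, rational numbers $e_C>0$, and lattices $\Lambda_V\subset\Vcal((u))$ on $C$ for $t=0$ and $V\in\Sigma$, with the following properties.
\begin{enumerate}[(1)]
\item If $p^mM_V\subset N_V\subset p^{-m}M_V$, then $u^m\Vcal[[u]]\subset\Lambda_V\subset u^{-m}\Vcal[[u]]$.
\item The classes $x_V:=[M_V:N_V]$ and $y_V:=[\Vcal[[u]]:\Lambda_V]$ have the same rank, and
\[
\int_ZP(x)=\sum_Ce_C\int_CP(y).
\]
Here $P$ is any polynomial of degree $d$ in the Chern characters of these classes and of vector bundles on $Z^\pf$.
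\item Let $k'$ be an algebraic closure of $k(C)$, and trivialize $\overline\Tcal$ over $k'$. There exists $g\in G(k'((u)))$ such that $\Lambda_{V,k'}=gV[[u]]$ for all $V\in\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
After altering $Z$, we may assume that the $x_V$ are defined on $Z$. Let $t$ be the coordinate of $\mathbf A^1$. Extension of scalars along $W(R)\to D_t(R)$ turns $M_V$ into a lattice $\widetilde M_V$ on $Z\times\mathbf A^1$. It equals $M_V$ where $t\neq0$, and $\Vcal[[u]]$ where $t=0$.

By Lemma \ref{lem lattices}, there is an alteration $Y\to Z\times\mathbf A^1$ such that the lattices $N_V$ on $\{t\neq0\}$ extend to lattices $\widetilde N_V\subset\widetilde M_V[1/u]$ on $Y$. We may assume that $Y$ is normal, and that the indices $[\widetilde M_V:\widetilde N_V]$ are given by chains whose quotients are vector bundles on $Y$. Let $\delta$ be the degree of the alteration and $Y_0,Y_1$ the fibers over $0,1\in\mathbf A^1$. Define the $C$ and $e_C$ by the equality of cycles $[Y_0]=\delta\sum e_C[C]$, and let $\Lambda_V$ be the restriction of $\widetilde N_V$ to $C$.

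Property (1) follows from Lemma \ref{lem lattices}(1). The morphism $Y\to\mathbf A^1$ is flat and projective, so vector bundles on $Y$ have the same Chern numbers on $[Y_0]$ and $[Y_1]$ (\cite[\S10.2]{Ful}). On each component of $Y_1$, the index $[\widetilde M_V:\widetilde N_V]$ is the pullback of $x_V$. Since $[Y_1]$ pushes forward to $\delta[Z]$, we obtain (2).

We now prove (3). Let $K$ be an algebraic closure of $k(Y)$. Choose a valuation ring $R$ of $K$ which dominates the discrete valuation ring $\Ocal_{Y,C}$. It is perfect and strictly henselian, and we may identify its residue field with $k'$. The ring $D_t(R)$ is $u$-adically complete with quotient $R$, so it is also strictly henselian. In particular, all $G$-torsors over it are trivial. Fix a trivialization of $\Tcal$ over $D_t(R)$.

Over $D_t(K)=W(K)$ the torsor $\Tcal'$ is trivial. Hence there exists $g_K\in G(D_t(K)[1/u])$ with $\widetilde N_{V,K}=g_K(V\otimes D_t(K))$ for all $V$. We claim that
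\begin{equation}\label{eq representative}
g_K\,G(D_t(K))\ \text{ contains an element }\ g_R\in G(D_t(R)[1/u]).
\end{equation}
Write $\widetilde N_{V_0,R}=b(V_0\otimes D_t(R))$ with $b\in GL(V_0)(D_t(R)[1/u])$. Then $b^{-1}g_K\in GL(V_0)(D_t(K))$. The quotient $GL(V_0)/G$ is an affine scheme, because $G$ is reductive (\cite[Cor.~9.7.7]{Alp}). The elements $b^{-1}$ and $b^{-1}g_K$ have the same image in it. By \eqref{intersection}, this image is a $D_t(R)$-point. Its fiber is a $G$-torsor, so it lifts to some $a\in GL(V_0)(D_t(R))$. Then $g_R:=ba$ lies in $G(D_t(R)[1/u])$, and $g_R^{-1}g_K$ lies in $G(D_t(K))$. This proves the claim.

For any $g_R$ as in \eqref{eq representative}, the lattices $\widetilde N_{V,R}$ and $g_R(V\otimes D_t(R))$ agree over $K$. They are therefore equal, by \eqref{intersection}. We take for $g$ the image of $g_R$ under the map induced by $D_t(R)\to k'[[u]]$. Passing to the given trivialization of $\overline\Tcal$ multiplies $g$ on the left by an element of $G(k'[[u]])$.
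\end{proof}

\section{The period class}

\subsection{Definition}
\begin{definition}
A $G$-shtuka on a variety $Z$ is a Witt torsor $\Tcal$ together with an isomorphism $\Phi:F^*\Tcal[1/p]\to\Tcal[1/p]$.
\end{definition}

Let $M_V$ be the lattices attached to $\Tcal$. We define
\begin{equation}
h_V:=[M_V:\Phi(F^*M_V)],\qquad \ch_j(\kappa_V):=\frac{\ch_j(h_V)}{q^j-1}\quad(j\geq1).
\end{equation}
The symbol $\kappa_V$ is used only through these Chern characters. Our main result is the following theorem, whose two parts are proved in sections \ref{subsec proof i} and \ref{subsec proof ii}.

\begin{theorem}\label{mainthm}\
\begin{enumerate}[(i)]
\item Let $(\Tcal,\Phi)$ be a $G$-shtuka on a projective variety $Z$ of dimension $d$. There exist rational numbers $a_S\geq0$ such that
\begin{equation}\label{eq main}
\int_ZP(\kappa)=\sum_{S\in\Scal_d}a_S\int_SP(\tau)
\end{equation}
for all Chern polynomials $P$ of degree $d$.
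\item For each $S\in\Scal_d$, there exist such a triple $(Z,\Tcal,\Phi)$ and a number $a>0$ with $\int_ZP(\kappa)=a\int_SP(\tau)$ for all $P$.
\end{enumerate}
\end{theorem}

\begin{rmk}\label{rmk Bott}
The numbers $\int_SP(\tau)$ are the same as in characteristic zero, since they can be computed on Bott-Samelson resolutions over $\ZZ_p$. Over $\mathbf C$, the rational cohomology of the neutral component of $\Gr$ is generated by the double suspensions of characteristic classes of $G$-bundles (\cite{Bott}), that is, by the $\ch_j(\tau_V)$. Hence there are Chern polynomials $P_S$ with $\int_{S'}P_S(\tau)=\delta_{S,S'}$ for $S,S'\in\Scal_d$. It follows that $a_S=\int_ZP_S(\kappa)$ is uniquely determined. We call $\sum a_S[S]$ the \emph{period class} of the shtuka.
\end{rmk}

\subsection{A comparison of Segre numbers}
Let $E$ be a vector bundle of rank $r>0$. Let $\pi:\PP(E)\to C$ be its bundle of rank one quotients, and put $\xi:=c_1(\Ocal(1))$. The Segre classes are $s_i(E):=\pi_*(\xi^{r-1+i})$. They are polynomials in $\ch_1(E),\ch_2(E),\dots$ which do not depend on $r$, and they generate the same $\QQ$-algebra.

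\begin{lemma}\label{lem Segre}
Let $C$ be a projective variety of dimension $d$ and $L$ a globally generated line bundle on it. For $1\leq j\leq l$, let $E_j,E'_j$ be globally generated bundles of rank $r_j>0$. Assume given maps $E'_j\to E_j\to E'_j\otimes L$ whose composite is multiplication by a nonzero section of $L$. Let $i_1,\dots,i_l$ be positive integers with sum $d$. Then
\[
0\leq\int_C\prod_js_{i_j}(E_j)-\int_C\prod_js_{i_j}(E'_j)\leq\sum_j(r_j+d)\int_Cc_1(L)\,s_{i_j-1}(E_j)\prod_{j'\neq j}s_{i_{j'}}(E_{j'}).
\]
\end{lemma}

\begin{proof}
The maps give a birational map between the fiber product of the $\PP(E_j)$ over $C$ and that of the $\PP(E'_j)$. We work on the closure of its graph. There the tautological classes $\xi_j,\xi'_j$ and the class $\ell:=c_1(L)$ are nef. The given maps respect the kernels of the tautological quotients generically, hence everywhere. So they induce nonzero maps of line bundles $\Ocal(\xi'_j)\to\Ocal(\xi_j)\to\Ocal(\xi'_j)\otimes L$. Therefore $\xi_j-\xi'_j$ and $\ell-(\xi_j-\xi'_j)$ are effective.

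Put $b_j:=r_j-1+i_j$. The difference to be estimated is the degree of $\prod\xi_j^{b_j}-\prod(\xi'_j)^{b_j}$. Changing one factor at a time, we write it as a sum of terms $(\xi_j-\xi'_j)\mu$, with $b_j$ terms for each $j$. Here $\mu$ is a monomial in the $\xi$'s and $\xi'$'s. An effective divisor has nonnegative degree against a product of nef classes, so
\[
0\leq(\xi_j-\xi'_j)\,\mu\leq\ell\,\mu\leq\ell\,\xi_j^{b_j-1}\prod_{j'\neq j}\xi_{j'}^{b_{j'}}.
\]
For the last inequality, replace the factors $\xi'$ of $\mu$ by the corresponding $\xi$, one at a time. Pushing forward to $C$ gives the result.
\end{proof}

\subsection{Proof of part (i)}\label{subsec proof i}
We first treat Chern polynomials which involve only a finite set $\Sigma$ of representations, containing $V_0$.

\medskip\noindent\emph{Step 1: Trivializations.} We may alter $Z$. Hence we may assume that $\overline\Tcal$ and the $h_V$ are defined on $Z$, and that $\overline\Tcal/B\to Z$ has a section. Then $\overline\Tcal$ comes from a $B$-torsor, so it is Zariski-locally trivial.

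Choose an ample line bundle $L$ and finitely many sections $\sigma_\alpha$ of $L$ without common zero, such that $\overline\Tcal$ is trivial on each set $\{\sigma_\alpha\neq0\}$. Trivializations give isomorphisms $\theta_\alpha:V\otimes\Ocal\to\Vcal$ on these sets. After replacing $L$ and the $\sigma_\alpha$ by a power, $\sigma_\alpha\theta_\alpha$ and $\sigma_\alpha\theta_\alpha^{-1}$ are regular on $Z$ for all $\alpha$ and all $V\in\Sigma$. We obtain maps
\begin{equation}\label{eq maps}
V\otimes\Ocal\longrightarrow\Vcal\otimes L\longrightarrow V\otimes L^2
\end{equation}
with composite $\sigma_\alpha^2$. Letting $\alpha$ vary, we see that $\Vcal\otimes L$ is globally generated. Finally, fix $c\geq1$ such that $p^{c-1}M_V\subset\Phi(F^*M_V)\subset p^{1-c}M_V$ for $V\in\Sigma$. All these choices are independent of the integer $n$ below.

\medskip\noindent\emph{Step 2: Iteration.} For $n\geq1$, consider the iterate
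\[
\Phi^n:=\Phi\circ F^*\Phi\circ\dots\circ F^{(n-1)*}\Phi:\ F^{n*}\Tcal[1/p]\longrightarrow\Tcal[1/p].
\]
Put $m:=cn$ and $N_V:=\Phi^n(F^{n*}M_V)$. Then $p^{m-1}M_V\subset N_V\subset p^{1-m}M_V$. By additivity of the index, $[M_V:N_V]=\sum_{i=0}^{n-1}F^{i*}h_V$.

Apply Proposition \ref{prop degeneration} to $\Tcal':=F^{n*}\Tcal$. On each of the resulting varieties $C$, define
\[
E_V:=\bigl(u^{-m}\Vcal[[u]]/\Lambda_V\bigr)\otimes L.
\]
This is a nonzero quotient bundle of $(u^{-m}\Vcal[[u]]/u^m\Vcal[[u]])\otimes L=(\Vcal\otimes L)^{\oplus2m}$. Hence it is globally generated, of rank at most $2cn\rk(V)$. Consider the following class on $Z$:
\[
\varepsilon_{V}:=\Bigl(m[\Vcal]+\sum_{i=0}^{n-1}F^{i*}h_V\Bigr)\cdot[L].
\]
By Proposition \ref{prop degeneration}(2), any Chern number of the $E_V$ and $L$, summed over the $C$ with weights $e_C$, equals the same Chern number of the $\varepsilon_V$ and $L$ on $Z$.

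The first factor of $\varepsilon_V$ has rank $O(n)$. For $j\geq1$, its $j$-th Chern character is $cn\ch_j(\Vcal)+(q^{nj}-1)\ch_j(\kappa_V)$. Therefore
\begin{equation}\label{eq asymptotic}
q^{-nj}\ch_j(\varepsilon_V)=\ch_j(\kappa_V)+O(nq^{-n}).
\end{equation}
The error term here is a combination of finitely many fixed classes on $Z$, with coefficients $O(nq^{-n})$.

\medskip\noindent\emph{Step 3: Removing the twist.} For each $C$, choose $\alpha$ such that $\sigma_\alpha$ does not vanish identically on $C$. By Proposition \ref{prop degeneration}(3), the generic lattices $\theta_\alpha^{-1}(\Lambda_V)$ come from a point $g\in\Gr(k')$. Since $\Gr$ is ind-projective, this point extends to a morphism $\gamma_C:C\to\Gr$ after an alteration of $C$. We divide $e_C$ by the degree of the alteration. In the same way, we may assume that all bundles and maps under consideration are defined on $C$.

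Let $E'_V$ be the pullback of $u^{-m}V[[u]]/gV[[u]]$ by $\gamma_C$. It is a quotient bundle of $(V\otimes\Ocal)^{\oplus2m}$. Take the direct sum of $2m$ copies of \eqref{eq maps}. By construction, these maps respect the kernels of the projections to $E'_V$, $E_V$ and $E'_V\otimes L^2$ at the generic point of $C$. They do so everywhere, because the quotients are vector bundles. We obtain maps $E'_V\to E_V\to E'_V\otimes L^2$ with composite $\sigma_\alpha^2$.

Define an effective $d$-cycle on $\Gr$ by
\[
z_n:=q^{-nd}\sum_Ce_C\,\gamma_{C*}[C].
\]
Let $P$ be a monomial of degree $d$ in the Segre classes attached to the $V\in\Sigma$. Apply Lemma \ref{lem Segre} on each $C$, with the line bundle $L^2$, and sum with the weights $e_C$. The ranks are $O(n)$. After summation, the integrals in the upper bound become integrals over $Z$ of $c_1(L^2)$ times a fixed polynomial of degree $d-1$ in the $\ch_j(\varepsilon_V)$. They are $O(q^{n(d-1)})$ by \eqref{eq asymptotic}. Thus
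\[
0\leq q^{-nd}\int_ZP(\varepsilon)-\int_{z_n}P(\tau)\leq O(nq^{-n}).
\]
Using \eqref{eq asymptotic} again, we find
\begin{equation}\label{eq limit}
\lim_{n\to\infty}\int_{z_n}P(\tau)=\int_ZP(\kappa).
\end{equation}
By linearity, this holds for all Chern polynomials of degree $d$ involving only $\Sigma$.

\medskip\noindent\emph{Step 4: Conclusion.} These polynomials form a finite-dimensional space. In its real dual, the functionals $P\mapsto\int_SP(\tau)$ for $S\in\Scal_d$ generate a rational polyhedral cone, which is closed. By Lemma \ref{lem Schubert} and \eqref{eq limit}, the cone contains the rational functional $P\mapsto\int_ZP(\kappa)$. This gives rational numbers $a_S\geq0$ which satisfy \eqref{eq main} for $\Sigma$.

Each Chern polynomial $P$ of degree $d$ defines a linear form $(a_S)\mapsto\sum a_S\int_SP(\tau)$ on the finite-dimensional space $\QQ^{\Scal_d}$. Choose $\Sigma$ so large that the forms coming from $\Sigma$ span all of them. A solution for $\Sigma$ and a solution for a larger finite set then give the same value to each of these forms. Hence a solution for $\Sigma$ satisfies \eqref{eq main} for all $P$. \qed

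\subsection{Proof of part (ii)}\label{subsec proof ii}
Let $w$ be the element of the affine Weyl group, minimal in its coset, which indexes $S$. Let $w=r_1\cdots r_d$ be a reduced expression. We use two facts about the Witt vector affine Grassmannian (\cite[\S1.4]{Zhu}, \cite[\S\S8--9]{BS}). First, its Schubert variety indexed by $w$ is the perfection of a projective variety $Z$ of dimension $d$. It carries a universal Witt torsor $\Tcal'$ with a trivialization $\beta$ of $\Tcal'[1/p]$. Write $N_V$ for the lattices of $\Tcal'$ and $M_V$ for those of the trivial torsor, and put $x_V:=[M_V:N_V]$. Second, $c_1(x_{V_0})$ is the class of an ample line bundle.

Put $\Phi:=\beta^{-1}\circ F^*\beta$. For the shtuka $(\Tcal',\Phi)$ we have $h_V=[N_V:F^*N_V]=F^*x_V-x_V$. Hence $\ch_j(\kappa_V)=\ch_j(x_V)$.

Apply Proposition \ref{prop degeneration} to the trivial torsor and $\Tcal'$. After altering the varieties $C$, we obtain morphisms $\gamma_C:C\to\Gr$ with $y_V=\gamma_C^*\tau_V$. Thus $\int_ZP(\kappa)=\int_zP(\tau)$ for $z:=\sum e_C\gamma_{C*}[C]$ and all $P$ involving only $\Sigma$. We claim that $\gamma_C$ factors through $S$.

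To each simple affine reflection $r$ corresponds a homomorphism $\iota_r:SL_2\to G$ over $\ZZ_p[u^{\pm1}]$. Let $K$ be an algebraically closed extension of $k$ and $t\in K$. Let $I\subset G(D_t(K))$ be the Iwahori subgroup and $I_r\supset I$ the minimal parahoric subgroup attached to $r$. Then $I_r$ contains $\iota_r(SL_2(D_t(K)))$, and $\iota_r$ identifies $I_r/I$ with $\PP^1(K)$. In both equal and mixed characteristic, the $K$-points of the Schubert variety of $w$ are the classes of the elements of $I_{r_1}\cdots I_{r_d}$.

Now take $R\subset K$ as in the proof of Proposition \ref{prop degeneration}. We have $\PP^1(K)=\PP^1(R)$, and $SL_2(D_t(R))$ acts transitively on this set. So each coset in $I_r/I$ has a representative in $\iota_r(SL_2(D_t(R)))$. Moving the factors in $I$ successively to the right, we can choose in \eqref{eq representative}
\[
g_R=\iota_{r_1}(g_1)\cdots\iota_{r_d}(g_d),\qquad g_i\in SL_2(D_t(R)).
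\]
Its image in $G(k'((u)))$ defines a point of $S$, which proves the claim.

Hence $z=a[S]$ with $a\geq0$. Taking $P=\ch_1(V_0)^d$ shows that $a>0$ and that $a$ does not depend on $\Sigma$. \qed

\subsection{Shimura varieties}
Let $X$ be the geometric special fiber of a Shimura variety of Hodge type with hyperspecial level at $p>2$, and let $\mathcal G$ be the associated reductive $\ZZ_p$-group. The crystalline cohomology of the universal abelian scheme, with its tensors, gives a $\mathcal G$-torsor over the Witt vectors of $X^\pf$. It has a Frobenius $\Phi$ of constant relative position (\cite[\S7.2]{XZ}, \cite[\S4]{SYZ}). Choose $q=p^f$ such that $\mathcal G$ splits over $W(\mathbf F_q)$, and let $G$ be its split form. Then $\Phi^f$ defines a $G$-shtuka on $X$.

The class $h_V$ is a sum of $f$ indices. Each is a Frobenius pullback of the index attached to $\Phi$ and to a Galois conjugate of $V$. After scaling by a power of $p$, Lemma \ref{lem constant} expresses these indices through the conjugate filtrations. The classes $\ch_j(\kappa_V)$ are therefore pulled back from the stack of zips. In other words, they are tautological in the sense of \cite{WZ}. Theorem \ref{mainthm} and Remark \ref{rmk Bott} give:

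\begin{corollary}\label{cor Shimura}
For each $S\in\Scal_d$, the tautological class $P_S(\kappa)$ has nonnegative degree on every complete $d$-dimensional subvariety of $X$.
\end{corollary}

No assumption is made on how the subvariety meets the Ekedahl-Oort strata.

\section{Hodge bundles}

In this section we take $q=p$.

\subsection{Schur polynomials}\label{subsec Schur}
For a partition $\lambda$, put $\Delta_\lambda:=\det(c_{\lambda_i+j-i})$. For $i>j\geq0$, put
\[
Q_{i,j}:=c_ic_j+2\sum_{r=1}^j(-1)^rc_{i+r}c_{j-r}.
\]
For a strict partition $\lambda$, add a zero part if necessary to make its length even, and let $Q_\lambda$ be the Pfaffian of $(Q_{\lambda_i,\lambda_j})_{i<j}$. Let $J\subset\QQ[c_1,c_2,\dots]$ be the ideal $(\ch_2,\ch_4,\dots)$. It is stable under $P\mapsto P^{[p]}$.

We use the following classical facts, in which $\Qcal$ denotes the tautological quotient bundle.
\begin{enumerate}[(a)]
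\item The $\Delta_\lambda$ form a basis of $\QQ[c_1,c_2,\dots]$. On the Grassmannian of rank $r$ quotients of $k^{r+r'}$, the Schubert classes are the $\Delta_\lambda(\Qcal)$ for $\lambda$ with $\lambda_1\leq r$ and at most $r'$ parts. The other $\Delta_\lambda(\Qcal)$ vanish (\cite[\S14.7]{Ful}).
\item The $Q_\lambda$ form a basis modulo $J$. On the Lagrangian Grassmannian of $k^{2r}$, the ideal $J$ vanishes on $\Qcal$, and the Schubert classes are the $Q_\lambda(\Qcal)$ with $\lambda_1\leq r$ (\cite[\S6]{Pra}).
\item In both cases, the basis dual to the Schubert classes again consists of Schubert classes. A Schubert class has nonnegative degree on each subvariety of complementary dimension (\cite{Kle}).
\end{enumerate}

\begin{proposition}\label{prop Schur}
Consider a $G$-shtuka on a projective variety $Z$ of dimension $d$.
\begin{enumerate}[(1)]
\item One has $\int_Z\Delta_\lambda^{[p]}(h_V)\geq0$ for all $V$ and all partitions $\lambda$ of $d$.
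\item Let $G=GSp_{2g}$ and let $V$ be the standard representation. Then $\int_ZQ^{[p]}_\lambda(h_V)\geq0$ for all strict partitions $\lambda$ of $d$. Moreover, $\int_ZP(h_V)=0$ for all $P\in J$ of degree $d$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $P^{[p]}(h_V)=P(\kappa_V)$. By Theorem \ref{mainthm}, it suffices to prove the corresponding statements for $\Delta_\lambda(\tau_V)$, $Q_\lambda(\tau_V)$ and $J$ on each $S\in\Scal_d$. For large $m$, the universal lattice maps $S$ to a Grassmannian of $u^{-m}V[[u]]/u^mV[[u]]$. The pullback of $\Qcal$ has the same Chern classes as $\tau_V$, which gives (1).

In case (2), the lattices parametrized by the neutral component are self-dual. Their images are therefore Lagrangian for the form $\mathrm{Res}_{u=0}\langle x,y\rangle\,du$. We conclude by (b) and (c).
\end{proof}

\subsection{Abelian varieties}
For an abelian scheme or a $p$-divisible group, let $\Omega$ be the bundle of invariant differentials.

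\begin{theorem}\label{thm ab}
Let $P\in\QQ[c_1,c_2,\dots]$ be homogeneous of degree $d$, and fix $g\geq2d$. Let $Z$ range over projective varieties of dimension $d$.
\begin{enumerate}[(i)]
\item If $P$ is a nonnegative combination of the $\Delta_\lambda^{[p]}$, then $\int_ZP(\Omega)\geq0$ for all $p$-divisible groups over $Z$, hence for all abelian schemes. Otherwise, the inequality fails for some abelian scheme of relative dimension $g$.
\item If $P$ is a nonnegative combination of the $Q_\lambda^{[p]}$ modulo $J$, then $\int_ZP(\Omega)\geq0$ for all principally polarized abelian schemes over $Z$. Otherwise, the inequality fails for one of relative dimension $g$.
\end{enumerate}
\end{theorem}

\begin{proof}
Evaluate the contravariant Dieudonn\'e crystal of a $p$-divisible group on the Witt vectors of $Z^\pf$. This gives a shtuka $(M,\Phi)$ for a general linear group, with $M/\Phi(F^*M)\simeq F^*\Omega$ (\cite[Prop.~4.3.10]{BBM}). A principal polarization gives a perfect alternating form on $M$ which $\Phi$ multiplies by $p$, hence a shtuka for a group of symplectic similitudes. The Chern numbers of $F^*\Omega$ are $p^d$ times those of $\Omega$. The inequalities thus follow from Proposition \ref{prop Schur}.

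For the converse, let $E$ be a supersingular elliptic curve and $A_0:=E^{2d}$. The kernel of Frobenius of $A_0$ is $\alpha_p^{2d}$. Let $Y$ be the Grassmannian of rank $d$ quotients $\Qcal$ of $\Omega_{A_0}$. The subbundle $\Qcal^\vee\subset\Lie(A_0)\otimes\Ocal_Y$ is the Lie algebra of a finite flat subgroup $H\subset\alpha_p^{2d}\times Y$. Put $A:=(A_0\times Y)/H$.

The group $H$ is the kernel of $A_0\times Y\to A$. It is also the kernel of the Frobenius of the vector group $\Qcal^\vee$. Computing its co-Lie complex in both ways gives an exact sequence
\[
0\to F^*\Qcal\to\Omega_A\to\Omega_{A_0}\otimes\Ocal_Y\to\Qcal\to0.
\]
Hence $\ch_j(\Omega_A)=(p^j-1)\ch_j(\Qcal)$ for $j\geq1$. For every polynomial $P'$, we obtain
\begin{equation}\label{eq extremal}
(P')^{[p]}(\Omega_A)=P'(\Qcal).
\end{equation}
Write $P=\sum b_\lambda\Delta_\lambda^{[p]}$. Every partition of $d$ fits in the $d\times d$ square. If $Z\subset Y$ is the Schubert variety dual to $\Delta_\lambda(\Qcal)$, then \eqref{eq extremal} gives $\int_ZP(\Omega_A)=b_\lambda$. This proves (i) for $g=2d$.

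The surface $E^2$ has a polarization whose kernel is the kernel of Frobenius (\cite{MB}, \cite{LO}). Let $\eta$ be the product of $d$ copies of it. Let $M_0$ be the Dieudonn\'e module of $A_0$. Then $\eta$ defines an alternating form $\psi$ on $M_0[1/p]$ for which the dual lattice of $M_0$ is $\Phi(F^*M_0)$. So $p\psi$ induces a symplectic form on $M_0/\Phi(F^*M_0)=F^*\Omega_{A_0}$. As $k$ is perfect, it comes from a symplectic form on $\Omega_{A_0}$. Let $Y'\subset Y$ be the corresponding Lagrangian Grassmannian.

At a closed point $y\in Y'$, the Dieudonn\'e module of $A_y$ is the kernel of $M_0\to F^*\Qcal_y$, which is self-dual for $\psi$. The quasi-isogeny $A\to A^\vee$ induced by $\eta$ is therefore an isomorphism on each closed fiber over $Y'$. Since $Y'$ is reduced, it is a principal polarization over $Y'$.

Write $P\equiv\sum b_\lambda Q_\lambda^{[p]}$ modulo $J$, and let $Z_\lambda\subset Y'$ be the Schubert variety dual to $Q_\lambda(\Qcal)$. By \eqref{eq extremal}, we have $\int_{Z_\lambda}P(\Omega_A)=b_\lambda$. This proves (ii) for $g=2d$. For larger $g$, in both parts, take the product with $E^{g-2d}$.
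\end{proof}

The examples of the introduction come from $\Delta_{2}=\frac12c_1^2-\ch_2$ and $\Delta_{1,1}=\frac12c_1^2+\ch_2$, and from the congruences $Q_3\equiv\frac16c_1^3+2\ch_3$ and $Q_{2,1}\equiv\frac16c_1^3-4\ch_3$ modulo $J$.

\begin{corollary}\label{cor cone}
Let $g\geq2d$. Consider the functionals $P\mapsto\int_ZP(\Omega)$, for $Z$ a complete $d$-dimensional subvariety of $\Acal_g\otimes k$. They generate a closed simplicial cone, whose extremal rays are given by the images of the $Z_\lambda$ for the strict partitions $\lambda$ of $d$.
\end{corollary}

\begin{proof}
After adding a level structure, $Z$ is covered by the base of a family. Its functional is then $\sum_\lambda\bigl(\int_ZQ_\lambda^{[p]}(\Omega)\bigr)\int_{Z_\lambda}$, and the coefficients are nonnegative. Conversely, $Z_\lambda\to\Acal_g\otimes k$ is finite, because $c_1(\Omega_A)=(p-1)c_1(\Qcal)$ is ample.
\end{proof}

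\begin{rmk}
The cone is unchanged if one allows subvarieties of a smooth projective toroidal compactification, with a level structure prime to $p$. Indeed, the Dieudonn\'e crystal and its pairing extend to a logarithmic Dieudonn\'e crystal, whose reduction is the canonical extension of $H^1_{\rm dR}$ (\cite[VI.4]{FC}, \cite[\S1.3]{MP}). Evaluating it on Witt vectors with the Teichm\"uller log structure gives a $GSp_{2g}$-shtuka on the compactification. By Lemma \ref{lem lattices}(2), the map $p\Phi^{-1}$ identifies $M/\Phi(F^*M)$ with a subbundle of $F^*(M/pM)$. This subbundle is $F^*\Omega$ in the interior, hence everywhere. So Proposition \ref{prop Schur} applies as before.
\end{rmk}

\subsection{Smooth proper families}
Let $f:X\to Z$ be a smooth proper morphism to a projective variety of dimension $d$. Assume that the sheaves $R^af_*\Omega^b_{X/Z}$ are locally free, that the Hodge-de Rham spectral sequence degenerates, and that the closed fibers have torsion-free crystalline cohomology. Fix $n\geq0$, and consider the Griffiths vector bundle
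\[
\Grif:=\bigoplus_{j\geq1}\mathrm{Fil}^jH^n_{\rm dR}(X/Z).
\]

\begin{corollary}\label{cor families}
For every partition $\lambda$ of $d$, one has $\int_Z\Delta_\lambda^{[p]}(\Grif)\geq0$.
\end{corollary}

\begin{proof}
For $\Spec(R)\subset Z^\pf$, the crystalline cohomology of $X_R$ over $W(R)$ is a perfect complex which commutes with base change. Its reduction modulo $p$ computes de Rham cohomology, which is locally free. So it is represented locally by a complex of finite free modules whose differentials vanish modulo $p$. By torsion-freeness, the differentials vanish at each closed point. They are therefore zero, since $R$ is reduced and its closed points are dense. Hence $H^n_{\rm crys}$ is a lattice $M$ on $Z$, compatible with passage to the fibers. It has a Frobenius $\Phi:F^*M\to M$.

We apply Mazur's theorem (\cite[Th.~8.26]{BO}) at the closed points. It says that the elementary divisors of $\Phi$ are given by the Hodge numbers, and that the subspaces of Lemma \ref{lem constant} form the conjugate filtration. In particular, $\det(\Phi)$ is locally a power of $p$ times a unit, so $(M,\Phi)$ is a shtuka. The Cartier isomorphism gives $C_j/C_{j-1}\simeq F^*R^{n-j}f_*\Omega^j_{X/Z}$. By Lemma \ref{lem constant},
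\[
[M:\Phi(F^*M)]=\sum_jj\,[F^*R^{n-j}f_*\Omega^j_{X/Z}]=[F^*\Grif].
\]
The result follows from Proposition \ref{prop Schur}(1).
\end{proof}

\end{document}
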